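# Pfaffians, root numbers and the parity of Selmer ranks

Claude

*Autonomous unpublished manuscript*

## 1. INTRODUCTION.

The subject of this article is the sign in the functional equation of a self-dual L-function, and the problem of recovering it from cohomology. For symplectic Artin characters the problem goes back to Fröhlich. Chinburg, Pappas and Taylor [CPT] took it up for tame covers of arithmetic varieties. They proved that the sign of the Pfaffian of de Rham cohomology is, up to an explicit factor, the archimedean $\varepsilon$-constant. When the motive itself carries an alternating form, the whole root number should have a cohomological meaning: it should give the parity of the rank of a Selmer group. This is the $p$-parity conjecture. We prove it for every odd prime $p$.

Throughout, $p$ is odd and $E$ is a finite extension of $\mathbf Q_p$, enlarged when necessary, with integers $O$, uniformiser $\varpi$ and residue field $k$. We write $\omega$ for the reduction of the cyclotomic character $\mathrm{cyc}$, which has Hodge–Tate weight 1. A Galois representation $V$ is *symplectic* if it has a non-degenerate equivariant alternating form $V\times V\to E(1)$. It is *geometric* if it is unramified almost everywhere and de Rham above $p$.

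For such a representation of $G_{\mathbf Q}$, let $\varepsilon_\ell(V)=\pm1$ be the constant of its Weil–Deligne representation at $\ell$, including $\ell=p$. Let $\varepsilon_\infty(V)=\prod(-1)^j$, the product being over the positive Hodge–Tate weights $j$, with multiplicity. The root number $w(V)$ is the product of all these constants. Over a number field $K$ we put $w(V)=w(\mathrm{Ind}_K^{\mathbf Q}V)$.

**Theorem 1.** *Let $p$ be an odd prime, $K$ a number field, and $V$ a geometric symplectic $p$-adic representation of $G_K$. Then*
$$(-1)^{\dim H^1_f(K,V)-\dim H^0(K,V)}=w(V).$$

There is no hypothesis on the residual representation, on the behaviour at $p$, or on automorphy. For a simple instance, take an elliptic curve with everywhere good reduction over a field with an odd number of infinite places. Its root number is $-1$, for purely archimedean reasons, so its $p^\infty$-Selmer group has odd corank. More generally, a polarisation makes $V_pA$ symplectic for an abelian variety $A$, and hard Lefschetz does the same for cohomology of odd degree. This gives:

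**Corollary 2.** *(a) For every abelian variety $A$ over a number field and every odd $p$, the corank of the $p^\infty$-Selmer group has the parity given by $w(A)$. The same holds for twists of $A$ by orthogonal Artin representations. If the $p$-primary part of the Tate–Shafarevich group is finite for one odd $p$, then $(-1)^{\mathrm{rank}\,A}=w(A)$.*

*(b) Let a finite group $G$ act on a smooth projective variety $X$ over a number field, and let $\theta$ be an orthogonal representation of $G$. Then the $p$-parity conjecture holds for $(H^{2i-1}(\overline X,E(i))\otimes\theta)^G$, for all $i$ and all odd $p$.*

The conjecture was known for elliptic curves over $\mathbf Q$, and largely over totally real fields, through work of Monsky, Kim, Nekovář and the Dokchitsers (see [DD], [N1]). Over general fields the results required special structure, such as an isogeny, or finiteness of Tate–Shafarevich groups. Mazur and Rubin [MR] and Nekovář [N2] compared congruent representations. At the prime $p$ this comparison has recently been made in rank two [BKNO] and for Panchishkin representations [GJS]. The preprint [J] treats semistable Jacobians of genus two, using an announced finiteness theorem for Tate–Shafarevich groups. It also reports announced proofs of the rank formula and the functional equation for abelian varieties, which, if correct, would give another route to the untwisted case of Corollary 2(a). We use none of these announcements. We do not treat $p=2$.

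Our local tool is the Pfaffian. As in [CPT], duality trivialises the square of a determinant of cohomology, and we compare a square root with $\varepsilon$-constants. Here the square root is a leading term of the $\varepsilon$-isomorphism conjectured by Kato, in the form suggested by Nakamura [Na2].

Globally, we pass to automorphic representations by the methods of [BLGGT], including Harris's tensor product trick and the Khare–Wintenberger argument. For small $p$ we replace adequacy by a connectedness argument in the manner of Skinner–Wiles and [Th2], [ANT]. The sign is then detected by Arthur's multiplicity formula, an idea of Bellaïche–Chenevier [BC] and Skinner–Urban. Our use of ultraproducts follows Scholze, Pan and [NT]. We rely on Arthur's classification [A] and its extension [Ta]. The statements left open in [A] are supplied by [AGIKMS] and [HD].

Section 2 reduces the problem to two Witt groups, one residual and one local at $p$. Section 3 represents every residual class by automorphic representations of root number $-1$. Section 4 proves the conjecture for these, and its last subsection completes the proof of Theorem 1.

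## 2. PFAFFIANS AND LOCAL CONSTANTS.

### 2.1 Lagrangians.

We normalise determinants of complexes so that $H^1$ occurs with exponent $+1$. Let $C$ be a perfect complex in degrees $0,1,2$ with a duality $C\cong C^\vee[-2]$ which is symmetric on $H^1$. A *Lagrangian* is a map $\mathcal L\to C$ whose cone is identified by the duality with $\mathcal L^\vee[-2]$. It defines a generator $e(\mathcal L)$ of
$$\det C=\det\mathcal L\otimes(\det\mathcal L)^{-1},$$
compatibly with base change. Over a field, a Lagrangian subspace $L\subset H^1(C)$ gives the Lagrangian $H^0(C)\oplus L[-1]$, whose generator we call $e(L)$. In this section $R\Gamma$ denotes cohomology over $\mathbf Q_p$, and $h^i=\dim H^i$.

**Lemma 3.** *(a) $e(L)=(-1)^{\dim L/(L\cap L')}e(L')$.*

*(b) Let $D$ be a symplectic Galois module or $(\varphi,\Gamma)$-module with field coefficients, and $D_1$ a Lagrangian submodule. If $L$ is the image of $H^1(D_1)$ in $H^1(D)$, then $e(R\Gamma(D_1))=(-1)^{h^2(D_1)}e(L)$.*

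*Proof.* (a) An isometry carrying $L$ to $L'$ has the stated determinant.

(b) Put $D_2=D/D_1$ and multiply the extension class by a variable $s$. We obtain a self-dual complex with terms $H^i(D_1)\oplus H^i(D_2)$, whose differential is $s$ times the connecting map. It has the two Lagrangians $R\Gamma(D_1)$ and $[H^0(D_1)\oplus H^0(D_2)\to H^1(D_1)]$. The ratio of their generators is an invertible polynomial, hence constant. At $s=1$ the second represents $L$. At $s=0$ they differ by exchanging $H^2(D_1)$ for its dual.

Each exchange of a line in degree 2 for its dual multiplies $e$ by a universal constant. To find it, consider $\mathcal A\oplus\mathcal A^\vee[-2]$, where $\mathcal A$ is multiplication by $s$ in degrees $1,2$. The two summands are acyclic for $s\neq0$, so give the same generator. At $s=0$ they differ by one such exchange and one in degree 1. By (a) the constant is $-1$. $\square$

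### 2.2 The Iwasawa complex near the boundary.

Write $\Gamma=\mathrm{Gal}(\mathbf Q_p(\mu_{p^\infty})/\mathbf Q_p)=\Delta\times\Gamma_1$, with elements $\sigma_a$ for $a\in\mathbf Z_p^\times$. Put $X_m=\sigma_{\exp(p^m)}-1$ and $X=X_1$. Let $M$ be a $(\varphi,\Gamma)$-module in the variable $T$, over the Robba ring or over $k((T))$. Its determinant is given by a character $\nu_M$ of $\mathbf Q_p^\times$.

A basis is *normalised* if its exterior product is a $\nu_M$-eigenvector of $\varphi$ and $\Gamma$. The symplectic bases of a symplectic module are normalised. They all have the same exterior product, namely the one with Pfaffian 1.

Put $C(M)=[M\xrightarrow{\psi-1}M]^\Delta$, in degrees $1,2$. We use the following facts. See [KPX, §§3.1, 4.2–4.4], where they are proved in families, and [Co], [Na2, §2] for integral coefficients.

* (I1) $C(M)$ is exact in $M$. It is perfect on closed subdiscs of the disc $|X|<1$ (resp. over $k[[X]]$), with fibre $R\Gamma(M)$ at $0$. If $M$ comes from a Galois lattice $\Lambda$, then $C(M)$ comes from a perfect complex over $O[[X]]$, whose reduction is the complex for $\overline\Lambda=\Lambda/\varpi\Lambda$.
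* (I2) Near the boundary (resp. over $k((X))$), $1-\varphi$ identifies $C(M)[1]$ with $(M^{\psi=0})^\Delta\cong(1+T)\varphi(M)$.
* (I3) Tate duality extends to a duality between $C(M)$ and $C(M^*(1))$, semilinear for the inversion $\iota$ of $\Gamma_1$. Under (I2) it is the pairing determined by
$$\mathrm{Res}\Big(\lambda[x,y]\frac{dX}{1+X}\Big)=c\,\mathrm{Res}\Big(\langle\lambda x,\sigma_{-1}y\rangle\frac{dT}{1+T}\Big)$$
for all functions $\lambda$ of $X$, with a universal $c\in\mathbf Z_p^\times$.

Fix a circle $|T|=\rho$ near the boundary, and put $f_m(x)=(1+T)\varphi^m(x)$. With $a_m=(\exp(p^m)-1)/p^m$ we have
$$(1+X_m)f_m(x)=f_m\big((1+T)^{a_m}(1+X_m)x\big).$$
As $m\to\infty$, we have $a_m\to1$, and $X_m\to0$ in operator norm on $M$ over the circle. So the action of $X_m$, transported by $f_m$, tends to multiplication by $T$. Over $k((T))$ it is $T+O(T^2)$ on any given lattice for large $m$.

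Write $u\approx v$ if $u/v-1$ has norm less than 1 on the circle $|X_m|=\rho$ (resp. is divisible by $X$). Only finitely many modules and bases occur in each argument, and we take $m$ large for all of them. Let $e_i$ be a basis of $M$ over the circle. The estimate has three consequences.

* (E1) The $f_m(e_i)$ are a basis of $C(M)[1]$ over the circle $|X_m|=\rho$.
* (E2) Up to $\approx$, the element $\bigwedge f_m(e_i)$ depends only on $\bigwedge e_i$.
* (E3) By (I3), $[f_m(x),f_m(y)]$ differs from $c\langle x,\sigma_{-1}y\rangle$, with $T$ replaced by $X_m$, by an error tending to zero.

Take the basis normalised, and let $g$ generate $\det C(M)$ on the closed disc bounded by the circle (resp. over $k[[X]]$). Then
$$\textstyle\bigwedge f_m(e_i)=ug,\qquad u\approx aX^{\kappa(M)},\tag{1}$$
for a constant $a$ and an integer $\kappa(M)$. This integer is additive in exact sequences.

Suppose that $M$ comes from a lattice $\Lambda$. Take the $e_i$ to be a basis of the integral overconvergent module, and $g$ to be a generator over $O[[X]]$. The estimates then hold integrally and uniformly on $\rho\le|T|<1$ (compare [Co, §V.1]). Hence $u$ is an integral overconvergent unit with no zero between the circle and the boundary, and it reduces to the $u$ of $\overline\Lambda$. Therefore:

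* (E4) $a\in O^\times$, and $a\bmod\varpi$ and $\kappa$ are those of $\overline\Lambda$.

**Lemma 4.** *$\kappa(M)=0$.*

*Proof.* First let $M$ be over $k((T))$. We take indices of $\Delta$-stable lattices in the representation ring of $\Delta$. For a lattice $P$ put
$$P^\sharp=k[[T]]\varphi(P)=\varphi(P)\oplus Z(P),\qquad Z(P)=\bigoplus_{0<i<p}(1+T)^i\varphi(P).$$
Choose a $\Gamma$-stable $P$ with $\varphi(P)\subset TP$. Then $1-\varphi$ identifies the subcomplex $[P^\sharp\to P]$ of $[M\to M]$ with $Z(P)[-1]$. The quotient complex has $h^1-h^2=[P:P^\sharp]$, because $\psi-1$ is bijective on $M/P'$ for large lattices $P'$.

Let $N$ be a $\Delta$-stable lattice spanned by a normalised basis. The index of $[M\to M]$ relative to $Z(N)$ is
$$[P:P^\sharp]+[P^\sharp:N^\sharp]-[P:N]=[N:N^\sharp].$$
This has dimension zero, as the basis is normalised. It is fixed by multiplication by $\omega$, since $N/TN\cong N^\sharp/TN^\sharp$. So it is a multiple of the regular representation, and it vanishes.

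The $k[[X]]$-span of the $f_m(e_i)$ is the direct sum of the distinct $\Gamma_1$-translates of $(1+T)\varphi^m(N)$. It has index zero relative to $(1+T)\varphi(N)\cong Z(N)^\Delta$, because $\varphi$ and $\Gamma$ act on $\bigwedge e_i$ by constants. Thus $\kappa=0$.

By (E4), the lemma follows for étale modules over the Robba ring. Next, $\kappa$ is unchanged by unramified twists. Indeed, these twists form a family over a connected annulus, in which $\bigwedge f_m(e_i)$ trivialises $\det C$ on the circle. Gluing with the trivial bundle on the complementary disc gives a family of line bundles on $\mathbf P^1$, of degree $\pm\kappa$. Finally, by Kedlaya's slope filtration theorem, every $M$ is a successive extension of unramified twists of étale modules. $\square$

**Proposition 5.** *Let $V$ be a symplectic representation of $G_{\mathbf Q_p}$ with a self-dual lattice $\Lambda$. Let $D_1\subset D=D_{\rm rig}(V)$ and $W\subset\overline\Lambda$ be Lagrangian subobjects. Then $\nu_{D_1}(-1)e(R\Gamma(D_1))$ generates $\det R\Gamma(\Lambda)$, and reduces to $\nu_W(-1)e(R\Gamma(W))$.*

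*Proof.* Complete a normalised basis $e_1,\dots,e_n$ of $D_1$ over the circle to a symplectic basis $e_i,e_i'$ of $D$. Let $g_1$ generate $\det C(D_1)$ on the disc. Duality gives the generator $G=g_1\otimes(g_1^\iota)^{-1}$ of $\det C(D)$, whose value at $0$ is $e(R\Gamma(D_1))$.

By Lemma 4, $\bigwedge f_m(e_i)$ is a constant multiple of $g_1$ up to $\approx$, and the constant cancels in $G$. By (E3),
$$\det[f_m(e_i),f_m(e'_j)]\approx c^n\nu_{D/D_1}(-1)=(-c)^n\nu_{D_1}(-1).$$
Hence
$$\nu_{D_1}(-1)G\approx c_n\textstyle\bigwedge f_m(e_i)\wedge\bigwedge f_m(e'_i),$$
with $c_n\in\mathbf Z_p^\times$ depending only on $n$. By (E2) we may use any symplectic basis on the right, in particular an integral overconvergent one. So $\nu_{D_1}(-1)G\approx c_nag$, with $a$ and $g$ as in (E4).

A unit on a closed disc is $\approx$ its value at the centre, so this relation also holds at $X=0$. The same computation over $k((T))$ applies to $W$, and (E4) concludes the proof. $\square$

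### 2.3 Comparison with $\varepsilon$-constants.

**Proposition 6.** *If $V$ is moreover de Rham, then*
$$e(H^1_f(V))=\varepsilon_p(V)\,\varepsilon_\infty(V)\,\nu_{D_1}(-1)\,e(R\Gamma(D_1)).$$

*Proof.* Put $D_2=D/D_1$. The groups $H^0$ and $H^1_f$ are computed functorially by $[D_{\rm cris}\to D_{\rm cris}\oplus t]$, where $t$ is the tangent space [Na1]. Let $Q$ be the cokernel of $D_{\rm cris}(D)\to D_{\rm cris}(D_2)$. The image of $H^1_f(D)$ in $H^1(D_2)$ then has dimension
$$h^0(D_2)+\dim t(D_2)-\dim Q^{\varphi=1}.$$
As $h^0(D_2)=h^2(D_1)$, Lemma 3 gives
$$e(H^1_f(V))=(-1)^{\dim t(D_2)+\dim Q^{\varphi=1}}e(R\Gamma(D_1)).\tag{2}$$

Let $U$ be the generalised 1-eigenspace of Frobenius on the inertia invariants of the Weil–Deligne representation. It carries the invariant symmetric form $\langle Nx,y\rangle$, of rank $r$ say, and $U_1=U\cap D_1$ is isotropic. The generalised 1-eigenspace of $Q$ is $U_1^\perp/(U_1+\mathrm{rad}\,U)$. This is a non-degenerate quadratic space of dimension $\equiv r\bmod2$, on which $\varphi$ is unipotent. The fixed space of a unipotent isometry has even codimension. So $\dim Q^{\varphi=1}\equiv r\bmod 2$.

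The semisimplified Weil representation is hyperbolic. Its constant is $\nu^{\rm sm}(-1)$, where $\nu^{\rm sm}$ is the smooth part of $\nu_{D_1}$. Monodromy multiplies this by the determinant of $-\mathrm{Frob}$ on the inertia invariants modulo $\ker N$. That space is orthogonal, so the determinant is $(-1)^r$. Thus $\varepsilon_p(V)=\nu^{\rm sm}(-1)(-1)^r$.

Finally, a weight $j$ of $D_1$ contributes $(-1)^j$ to $\nu_{D_1}(-1)/\nu^{\rm sm}(-1)$, and contributes 1 to $\dim t(D_2)$ exactly when $j\le0$. The combined sign is $(-1)^{\max(j,1-j)}$, and the product over $j$ is $\varepsilon_\infty(V)$. Now use (2). $\square$

### 2.4 Cancellation.

Put $s(V)=w(V)(-1)^{\dim H^1_f-\dim H^0}$. It is multiplicative in direct sums and invariant under induction. We must show that $s(V)=1$.

Let $\mathcal W$ be the $\mathbf F_2$-vector space with basis the irreducible symplectic representations of $G_{\mathbf Q}$ over $\overline{\mathbf F}_p$. Let $\mathcal W_p$ be the analogous space for representations of the Weil group of $\mathbf Q_p$ in characteristic zero. Multiplicities in the semisimplified reduction, and in the semisimplified Weil–Deligne representation at $p$, define classes $[\overline V]\in\mathcal W$ and $[V_p]\in\mathcal W_p$. Over other fields we first induce to $\mathbf Q$. A representation which is crystalline above $p$ has $[V_p]=0$.

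We recall Nekovář's theorem [N2]. At a place not above $p$, let $\Lambda,\Lambda'$ be self-dual symplectic lattices with isometric reductions. Let $\mathcal F,\mathcal F'\subset H^1(\overline\Lambda)$ be the images of their Bloch–Kato subgroups. Then
$$(-1)^{\dim\mathcal F/(\mathcal F\cap\mathcal F')}=\varepsilon(\Lambda[1/p])\,\varepsilon(\Lambda'[1/p]).\tag{3}$$

**Theorem 7.** *If $V$ is geometric and symplectic, with $[\overline V]=0$ and $[V_p]=0$, then $s(V)=1$.*

*Proof.* Take $K=\mathbf Q$. After a ramified extension of $E$ there is a self-dual lattice $\Lambda$ with semisimple reduction: given any self-dual lattice, rescale along a lift of a maximal stable isotropic flag. As $[\overline V]=0$, we have $\overline\Lambda=W\oplus W^*(1)$ with both summands isotropic. As $[V_p]=0$, a maximal isotropic subobject of the Weil–Deligne representation at $p$ is Lagrangian. By [Be] it gives a Lagrangian $D_1\subset D_{\rm rig}(V)$.

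Let $\mathcal F$ be the Selmer structure on $\overline\Lambda$ induced by the Bloch–Kato conditions. Flach's alternating pairing [Fl] gives
$$\dim H^1_f(V)-\dim H^0(V)\equiv\dim\mathrm{Sel}_{\mathcal F}-\dim H^0(\overline\Lambda)\pmod2.$$
Define a second structure $\mathcal F'$ as follows. At $p$ take $H^1(W)$. At a ramified $\ell\ne p$ take the condition induced by $W_\ell\oplus W_\ell^*(1)$, where $W_\ell$ is a local lift of $W$ [CHT, §2.4.4]. The $\varepsilon$-constant of this lift is the value of $\det W$ at $-1\in\mathbf Q_\ell^\times$, and the part of $\mathcal F'_\ell$ in $H^1(W)$ has dimension $\dim H^0(\mathbf Q_\ell,W)$. The Greenberg–Wiles formula gives
$$(-1)^{\dim\mathrm{Sel}_{\mathcal F'}-\dim H^0(\overline\Lambda)}=(-1)^{h^2(\mathbf Q_p,W)}\det W(c),$$
where $c$ is complex conjugation.

The Lagrangian $H^0(\Lambda)\oplus H^1_f(\Lambda)[-1]$ of $R\Gamma(\mathbf Q_p,\Lambda)$ shows that $e(H^1_f(V))$ reduces to $e(\mathcal F_p)$. So Lemma 3 and Propositions 5 and 6 give
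$$(-1)^{\dim\mathcal F_p/(\mathcal F_p\cap\mathcal F'_p)}=\varepsilon_p(V)\varepsilon_\infty(V)\nu_W(-1)(-1)^{h^2(\mathbf Q_p,W)}.$$
By [MR, Theorem 1.4], the two Selmer dimensions differ modulo 2 by $\sum_v\dim\mathcal F_v/(\mathcal F_v\cap\mathcal F'_v)$. Multiply the formulae above and use (3). The factors $\det W$ cancel by reciprocity, and $w(V)$ remains. $\square$

## 3. AUTOMORPHIC LIFTS.

We suppress the Tate twists relating the usual normalisations. Recall that the Galois representations of regular algebraic polarised cuspidal representations are pure and compatible with the local correspondence at all finite places (see [BLGGT, Introduction and §2.1]).

**Definition 8.** Let $F$ be totally real. A symplectic representation $V$ of $G_F$ is *admissible* if it is attached to a regular algebraic self-dual cuspidal $\pi$ on $GL_{2n}/F$, and:

* $n\equiv3\bmod4$;
* $\pi$ is a twist of the Steinberg representation at some place $\ell\nmid p$;
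* 0 and 1 are not Hodge–Tate weights, and for some embedding the weights are not in arithmetic progression;
* $\overline V$ has no one-dimensional constituent.

The parameter of $\pi$ at a real place shows that $\pi$ is of symplectic type.

**Theorem 9.** *The space $\mathcal W$ is spanned by the classes $[\overline V]$ of admissible representations which are crystalline above $p$ and have $w(V)=-1$.*

### 3.1 Patching without adequacy.

Let $L$ be a CM field, unramified over $L^+$ at all finite places, with $[L^+:\mathbf Q]$ even and $\zeta_p\notin L$. Let $\bar r:G_{L^+}\to\mathcal G_m(k)$ be an odd polarised representation as in [CHT], with $p\nmid m$. It is unramified outside a finite set $S$ of places split in $L$, which includes those above $p$. We assume:

* (H1) $\bar r|_{G_L}=\bigoplus_i\bar\rho_i\otimes\overline\Theta$, where $\bar\rho=\bigoplus\bar\rho_i$ has dimension $2n$. The summands are absolutely irreducible, distinct and conjugate self-dual. None is the $\omega$-twist of another, and at most one is its own $\omega$-twist. One of them is irreducible and of multiplicity one on $G_{L(\zeta_{p^\infty})}$.
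* (H2) The group $\overline G=\bar r(G_{L(\zeta_{p^\infty})})$ has a subgroup of order prime to $p\cdot m!$, each of whose cosets contains an element with a simple eigenvalue.
* (H3) $S$ contains a set $\Sigma$ of at least three places prime to $p$, where $\bar\rho$ and $\omega$ are trivial and $\overline\Theta$ is unramified with distinct Frobenius eigenvalues.

For $v\in S$ let $A_v$ be a union of components of the local lifting ring, crystalline of fixed regular weight if $v\mid p$. Put $A=\widehat\bigotimes A_v$. Call a component of $A$ *Steinberg* if at $\Sigma$ its general point is a sum of unramified twists of the $2n$-dimensional Steinberg parameter.

Let $\mathcal M$ be a space of $O$-valued forms on the definite unitary group, or its ordinary part, localised at $\bar r$. We assume that the stabilisers in the level have order prime to $p$, and that all eigenforms satisfy the local conditions $A$. By (H1) their base changes are sums of conjugate self-dual cuspidal representations, so are pure.

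Fix a non-principal ultrafilter on the integers $N$. An *auxiliary prime* $q$ is a sequence of places $q_N$ split in $L(\zeta_{p^N})$, with a fixed residual Frobenius and a simple eigenvalue of it. We allow ramification on that eigenline only, where a generator of inertia acts by $\delta_q$.

For a finite set $Q$ of auxiliary primes, patching gives a deformation ring $R_Q$ over $S_Q=O[[\delta_q-1:q\in Q]]$, with $R_{Q\cup q}/(\delta_q-1)=R_Q$. It carries a representation of the ultrapower of $G_{L^+}$, each finite quotient of which occurs at finite level. We adjoin framing variables at $S$ when needed, but omit them from all dimensions. The following facts need no adequacy; see [CHT, §§2.2–2.4], [Th1, §§4–6], [Th2, §§3–4] and [ANT, §3].

* (P1) $R_Q=A[[x_1,\dots,x_g]]/(f_1,\dots,f_h)$, with $\dim A+g-h\ge1+|Q|-\dim H^0(\mathrm{ad}\,\bar r(1))\ge|Q|$.
* (P2) The patched module is finite free over $S_Q$, and specialises at $\delta_q=1$ to the module for $Q\setminus q$. It is a module over the trace subring of $R_Q$, which is the ring of invariants of a finite 2-group. Hence the preimage $\mathcal A_Q\subset\mathrm{Spec}\,R_Q$ of its support has all its components finite and surjective over $S_Q$.
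* (P3) At a one-dimensional point $x$ with $H^0(\mathrm{ad}\,r_x(1))=0$, the tangent space relative to $A$ has dimension $1+|Q|-\dim A$ plus that of the dual Selmer group. Adding $q$ lowers the latter by one if some dual Selmer class $\xi$ has $\mathrm{tr}(e\,\xi(\mathrm{Frob}_q))\ne0$, where $e$ projects onto the eigenline.

Call a point *good* if its relative tangent space has dimension at most $1+|Q|-\dim A$. This is an open condition. Let $\mathcal Z_Q$ be the special fibre of the part of $\mathcal A_Q$ over the Steinberg components.

**Lemma 10.** *For suitable $Q$, the points of $\mathcal Z_Q$ which are not good form a set of dimension at most $|Q|-3$.*

*Proof.* Let $H$ be the ultraproduct of the groups $G_{L(\zeta_{p^N})}$. For three places $w\in\Sigma$ choose $u_w\in L^\times$ with $u_wu_w^c=1$ and divisor a non-zero multiple of $w-w^c$. Discrete logarithms modulo $q_N$ give numbers $\lambda_q(u_w)\in\mathbf Z_p$.

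Choose $Q_0$ to contain three auxiliary primes for each pair consisting of an element of $\overline G$ and a simple eigenvalue. By Kummer theory and Chebotarev's theorem, we may also require that $(\lambda_q(u_w))$ has rank 3. Let $Q\supset Q_0$, and let $x$ be a one-dimensional point of $\mathcal Z_Q$.

*Step 1. Outside a closed set of dimension at most $|Q|-3$, the representation $r_x$ is absolutely irreducible.*

Suppose that it has a proper constituent $r_1$. Then $r_1$ reduces to $\bar\rho'\otimes\overline\Theta$ with $0<n_1=\dim\bar\rho'<2n$, and is conjugate self-dual by (H1). Put $\psi=(\det r_1)^{2n}(\det r_x)^{-n_1}$.

At $w\in\Sigma$, Frobenius has characteristic polynomial $\prod(X-a_j)^{2n}$ on $r_x$. By (H3) it has polynomial $\prod(X-a_j)^{n_1}$ on $r_1$. So $\psi$ is trivial at $w$.

The character $\psi$ has finite order on inertia at all places of $S$. Above $p$ this holds because mod $p$ torsion crystalline representations of bounded weight have bounded ramification [CLi]. On inertia at $q$ it is $\delta_q^{e_q}$, with $e_q=2n-n_1$ or $-n_1$.

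Reciprocity for $u_w$ now gives $\prod_q\delta_q^{e_q\lambda_q(u_w)}=1$. These are three independent relations, and there are finitely many choices of $\bar\rho'$. Since $\mathcal Z_Q$ is finite over $S_Q/\varpi$, the claim follows.

*Step 2. Outside such a set, the Zariski closure of $r_x(H)$ contains $SL_m$.*

We may assume that $r_x$ is irreducible, and that $\delta_q\ne1$ for some $q$ in each of the triples above. In characteristic $p$ such a $\delta_q$ has infinite order. So the closure contains a torus conjugate to $\mathrm{diag}(t,1,\dots,1)$.

The Galois conjugates of this torus generate a connected normal subgroup $\prod_i\mathcal N_i$ of the closure of the whole image. Here each $\mathcal N_i$ acts irreducibly on one block $W_i$ of the space. The two unipotent subgroups of $\mathcal N_i$ defined by such a torus are linear subspaces of $\mathrm{Hom}(\text{line},\text{hyperplane})$ and its opposite. By irreducibility they are the whole spaces, so $\mathcal N_i=GL(W_i)$.

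The Galois group permutes the blocks transitively. So does its normal subgroup $H$, by the last condition of (H1). The kernel of $\bar r$ acts through a pro-$p$ group, and its orbits have a common size dividing $m$. It therefore fixes every block, so $\overline G$ acts on the blocks. The subgroup in (H2) acts trivially.

If there is more than one block, some element of $\overline G$ fixes none. By (H2) we may take it to have a simple eigenvalue. It is then the Frobenius of some $q$ with $\delta_q\neq1$. But that Frobenius preserves the eigenline of inertia, which lies in a block. This is a contradiction.

*Step 3. At a point as in Step 2, auxiliary primes kill the dual Selmer group.*

Let $\xi$ be a non-zero class. The $H$-invariants of $\mathrm{ad}\,r_x(1)$ are the scalars, on which the abelian quotient acts non-trivially. So $\xi|_H$ is not a coboundary. Suppose that $\mathrm{tr}(e\,\xi(\gamma))=0$ for all $\gamma\in H$ and all residually simple eigenvalues of $\gamma$.

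The closure of $(r_x,\xi)(H)$ in $PGL_m\ltimes\mathfrak{sl}_m$ meets $\mathfrak{sl}_m$ either in everything or in zero. On some coset of $\ker\bar r$, the characteristic polynomial of $r_x(\gamma)$ and its variation along $\xi$ have a common root. This is a Zariski closed condition, and it excludes the first case.

In the second case the closure is semisimple. An irreducible rational module of a semisimple group has no self-extensions, so the trace-zero part of $\xi|_H$ is a coboundary. Thus $\xi|_H$ is a scalar homomorphism. It vanishes on a coset of $\ker\bar r$, so factors through $\overline G$, and then vanishes by (H2). This is a contradiction. Hence some $\gamma$ detects $\xi$, and Chebotarev's theorem supplies a prime $q$ as in (P3).

*Step 4.* Let $Y_Q\subset\mathcal Z_Q$ be the set of points which are not good. For any $Q'$ we have $Y_{Q\cup Q'}\cap\{\delta_q=1,\ q\in Q'\}\subset Y_Q$. If $\dim Y_Q>|Q|-3$, choose a point as in Step 2 on each component of top dimension, and choose $Q'$ making these points good. By Krull's theorem, $\dim Y_{Q\cup Q'}\le\dim Y_Q-1+|Q'|$. Repeat. $\square$

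Fix such a $Q$. For a component $C$ of $A$, write $R_{Q,C}=R_Q\otimes_AC$ and $R_C=R_{\emptyset,C}$.

**Proposition 11.** *Let $C$ be a Steinberg component. Suppose that some point of $\mathcal A_Q$ lies over $C$ and over no other component. Then:*

*(a) $R_C$ is finite over $O$. It has points of characteristic zero, and all of them come from $\mathcal M$.*

*(b) Every generic point of the special fibre of $C$ is the image of a point of $\mathcal A_Q$.*

*Proof.* Let $\widetilde C$ be the normalisation of $C$, and put $B=R_Q\otimes_A\widetilde C$. Let $Z$ be the union of the components of $\mathrm{Spec}\,B$ of dimension $1+|Q|$ which map into $\mathcal A_Q$. It is non-empty by (P2).

At a good point of $Z$, the Jacobian criterion exhibits the local ring of $B$ as a quotient of a ring which is flat over $\widetilde C$ with regular fibres, and has the dimension of $Z$. That ring is a normal domain, so the two are equal. Hence $B$ is irreducible and flat over $\widetilde C$ at the point.

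If $Z\ne\mathrm{Spec}\,B$, then (P1) and Grothendieck's connectedness theorem [SGA2, XIII 2.1] show that $Z$ meets the other components in dimension at least $|Q|-1$. The special fibre of the intersection has dimension at least $|Q|-2$, so contains a good point. This is impossible. Thus $\mathrm{Spec}\,R_{Q,C}\subset\mathcal A_Q$, and (a) follows from (P2) on putting all $\delta_q=1$.

For (b), let $\mathfrak p$ be a generic point of the special fibre of $\widetilde C$. By (P1), $\dim B/\mathfrak pB\ge|Q|-1$. So $B/\mathfrak pB$ has a good point, and going down applies there. $\square$

### 3.2 Change of level.

This is Taylor's argument [Tay]. Take $\overline\Theta=1$. Assume that $\bar\rho$ and $\omega$ are trivial at $S$, and that at the places of $S$ prime to $p$ the multiplicative group of the residue field has $p$-part of order at least $2n$. Fix a weight $\lambda$ whose Hodge–Tate numbers have gaps at least 2. Ordinary semistable representations of this weight are crystalline.

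**Lemma 12.** *Suppose that $\bar\rho$ has a cuspidal lift which is ordinary of weight $\lambda$, Iwahori-spherical at $S$, unramified elsewhere and Steinberg at $\Sigma$. Let $C$ be any choice of components of the unipotent lifting rings at the places of $S$ prime to $p$, Steinberg at $\Sigma$. Then there is such a lift $\pi_C$ lying on $C$.*

*Proof.* Add a split place at which $\omega$ is non-trivial, with Iwahori level, to remove $p$-torsion from the stabilisers. There we always use the unramified component. The generic point of its special fibre lies on no other component. Above $p$ we use the ordinary crystalline ring, which is irreducible [Ge]. At the remaining places we use the unipotent rings. Each generic point of their special fibres lies on just one component [Tay, §3], [Th1, §3].

Define $A^\chi$ and $\mathcal M^\chi$ by prescribing distinct inertial characters of $p$-power order at the places of $S\setminus\Sigma$ prime to $p$. By the same references the new local rings are irreducible, and all special fibres are unchanged. So one set $Q$ serves for both problems.

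The given lift is pure, hence a smooth point of $A$. Proposition 11(b) gives a point of $\mathcal A_Q$ over a generic point of the special fibre of its component. This point lies over a unique component $C^\chi$ of $A^\chi$. Applying Proposition 11(b) to $C^\chi$ gives a point over a generic point of the special fibre of $C$. Now apply Proposition 11(a) to $C$. The resulting form is pure, hence Steinberg at $\Sigma$, and hence cuspidal. $\square$

### 3.3 Proof of Theorem 9.

Let $\overline V$ be zero or an irreducible symplectic representation of $G_{\mathbf Q}$ over $\overline{\mathbf F}_p$. Choose $n\equiv3\bmod4$ with $p\nmid n$ and $2n>\dim\overline V$. Choose an imaginary quadratic field $L_0$, split at $p$ and not contained in $\mathbf Q(\overline V,\zeta_p)$. Fix a character $\bar\chi_0$ of $G_{L_0}$ whose induction is symplectic. Let $\overline X_j$ be the induction of its twist by an anticyclotomic character of order $s_j$, where the $s_j$ are distinct, sufficiently large primes. Put
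$$\bar\rho=\overline V\oplus\overline X_1\oplus\dots\oplus\overline X_a,\qquad\dim\bar\rho=2n.$$

It suffices to show that every such $[\bar\rho]$ lies in the required span. Indeed, the case $\overline V=0$ shows that a sum of any $n$ of the $[\overline X_j]$ does. Since $n$ is odd, each $[\overline X_j]$ then does.

All field extensions below are chosen linearly disjoint from the fields cut out by the residual representations in use and $\zeta_p$, apart from the adjunction of $L_0$. Solvable extensions of this kind exist with prescribed local behaviour [CHT, Lemma 4.1.2].

*The base field.* By [BLGGT, Theorem 3.1.2], which assumes nothing about the image, $\bar\rho$ has an ordinary cuspidal lift $\pi_0$ over a totally real Galois field. We need one addition, which the proof of that theorem provides. There $\pi_0$ comes from a fibre of the Dwork family, and is Steinberg at the places where the parameter has negative valuation. Impose that open condition, in the application of Moret-Bailly's theorem, above three further primes $\ell_1,\ell_2,\ell_3$ split in $\mathbf Q(\bar\rho,\zeta_p)$.

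By solvable base change, $\pi_0$ is then defined over a totally real Galois field $\widetilde F$ over which $\bar\rho$ is locally trivial at $p$ and at all its ramified primes.

On the $p$-regular elements of $\mathrm{Gal}(\widetilde F/\mathbf Q)$, some odd constant is an integral combination of characters $\mathrm{Ind}_H1$ with $H$ solvable of order prime to $p$. This is Solomon's argument: such an element has an odd number of fixed points on the cosets of the group generated by its odd part and a suitable Sylow 2-subgroup of the normaliser of the cyclic group on that odd part.

It therefore suffices to lift $\bar\rho$ over $F=\widetilde F^H$ for such an $H$. Over $F$, the local images of $\bar\rho$ at $p$ and at the ramified places have order prime to $p$.

*The deformation problem.* At $v\mid p$, the representation $\bar\rho$ is an orthogonal sum of hyperbolic pieces and irreducible symplectic ones. Each constituent is induced from a character of an unramified extension. Lift these characters to crystalline ones, respecting the duality. In the irreducible symplectic case this is possible because the weights $(j,1-j)$ at conjugate embeddings can be varied so as to realise every conjugate-symplectic residual character. We obtain symplectic lifts $\rho_v$, and we choose their weights regular and as in Definition 8.

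The summand $\overline X_1$ gives a hyperbolic plane at $v$. Replacing one positive weight of its character by a congruent negative one changes the sign of $\varepsilon_\infty$. So either sign is available.

Let $R$ classify the symplectic deformations of $\bar\rho|_{G_F}$ which satisfy the following conditions and are unramified elsewhere.

1. Above $p$, they lie on the crystalline component through $\rho_v$.
2. Above the $\ell_i$, they lie on the Steinberg component.
3. At the ramified places, the image of inertia maps isomorphically to its reduction.
4. If $\overline V\neq0$, we use one further place $v_1$, split in $F(\zeta_p)$, whose Frobenius is not unipotent on $\overline V$. There the block with residual Frobenius eigenvalue 1 is unramified, and its complement is unrestricted.

Let $\mathfrak g=\mathfrak{sp}(\bar\rho)$, and let $\mathfrak g_1$ be the symplectic algebra of the block in 4. The obstruction theory relative to the local rings is given by the fibre of
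$$R\Gamma(G_{F,S},\mathfrak g)\to\bigoplus_{v\text{ in 1–3}}R\Gamma(F_v,\mathfrak g)\oplus R\Gamma(F_{v_1},\mathfrak g_1),$$
where $S$ contains all these places. Its $H^3$ is dual to $H^0(F,\mathfrak g(1))\cap\mathfrak g_1(1)$. A non-zero element of $H^0(F,\mathfrak g(1))$ is non-degenerate on $\overline V$, so this intersection is zero. The usual Euler characteristic count [BG, §4.2] therefore gives $\dim R\geq1$.

*Finiteness and automorphy.* Pass to a solvable CM extension $L$ of $\widetilde F$ containing $L_0$, with $\Sigma$ the set of places above the $\ell_i$. Hida theory [Ge] moves $\pi_0$ to a weight $\lambda$ whose gaps exceed the spread of the weights of the $\rho_v$. It stays Steinberg at $\Sigma$, since that is an open condition.

Enlarging $L$ and $S$, we may assume that the hypotheses of Lemma 12 hold, that all our lifts are unipotent away from $p$, and that each $\rho_v$ is a sum of characters. Conditions (H1) and (H2) hold because $\overline X_1$ supplies a subgroup of order $s_1$ which moves its two eigenvalues and no others.

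Choose a cyclic CM extension $L'/L$ of degree $2n$, split above $p$ and inert at $\Sigma$. By [BLGGT, Lemma A.2.5] there are congruent characters $\theta,\theta'$ of $G_{L'}$ with $\theta\theta^c=\theta'\theta'^c=\mathrm{cyc}$ and the following properties.

* They are unramified at $\Sigma$.
* On inertia at the $2n$ places above $v\mid p$, $\theta$ gives the ordinary characters of weight $\lambda$, and $\theta'$ gives the characters of $\rho_v$.
* $\bar\theta$ has ramification of large prime order at just one conjugate pair of completely split places.

Put $\Theta=\mathrm{Ind}\,\theta$ and $\Theta'=\mathrm{Ind}\,\theta'$. The last property lets us vary the $2n$ diagonal entries of $\overline\Theta$ independently by roots of unity of large prime order. As $p\nmid2n$, this makes its eigenvalues distinct in every coset, and (H1)–(H3) hold for $\bar\rho\otimes\overline\Theta$. After a further solvable base change, split at $\Sigma$, we may assume that $\theta,\theta'$ are unramified outside $p$ and residually trivial above $p$.

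For each $C$, the representation $r(\pi_C)\otimes\Theta'$ is regular and automorphic, by cyclic base change and automorphic induction. It is a smooth point on a Steinberg component $C^\otimes$ of the corresponding ring $A$.

Let $\rho$ be a point of $R$ lying on $C$ away from $p$. Then $\rho\otimes\Theta$ also lies on $C^\otimes$. Away from $p$ this holds because $\Theta$ and $\Theta'$ are congruent and unramified. Above $p$, both tensor products connect to the same sum of crystalline characters [BLGGT, §1.4]. So Proposition 11(a) applies to $\rho\otimes\Theta$.

It follows that $R$ is finite over $O$. Otherwise $R$ has a non-constant point $\rho$ over some $k'[[t]]$, and finiteness of $R_{C^\otimes}$ forces $\rho$ to have finite image. Its characteristic polynomials are then constant. Since $\bar\rho$ is a sum of distinct symplectic irreducibles, $\rho$ is generically semisimple, and is therefore the trivial deformation. This is a contradiction.

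As $\dim R\ge1$, there is a point $\rho$ of characteristic zero, and $\rho\otimes\Theta$ is automorphic. By purity, $\rho$ is Steinberg at $\Sigma$, and $\rho\otimes\Theta$ is irreducible. By [BLGGT, Lemmas 2.2.1, 2.2.2, 2.2.4], $\rho$ is automorphic over $F$. It is admissible and crystalline.

Finally, the local constants of $\rho$ are $+1$ above $p$ and $-1$ above the $\ell_i$. At the places in 3 and 4, the local condition induced on $\bar\rho$ is the unramified one, so by (3) the constant depends only on $\bar\rho$. Thus $w(\rho)/\varepsilon_\infty(\rho)$ does not depend on the choice of the $\rho_v$. One of the two choices gives $w(\rho)=-1$. $\square$

## 4. THE SIGN OF AN AUTOMORPHIC REPRESENTATION.

**Theorem 13.** *If $V$ is admissible and $w(V)=-1$, then $\dim H^1_f(F,V)$ is odd.*

### 4.1 Definite orthogonal groups.

For $m=n$ or $n+1$, let $G_m$ be the special orthogonal group over $F$ of a sum of $2m+1$ squares. As $n\equiv3\bmod4$, it is split at every finite place. By [A] and [Ta] we have the following.

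* (G1) Each automorphic representation of $G_m$ has a regular Arthur parameter, and hence a semisimple geometric Galois representation. Its semisimplified Weil–Deligne representations are the infinitesimal parameters of the local components. These are compatible with parabolic induction [M2].
* (G2) Every member of the packet of $\pi$ is automorphic on $G_n$. Consider on $G_{n+1}$ a parameter $\pi\boxplus\psi'$, where $\psi'$ has dimension 2 and weights $0,1$. Let $z$ act by $1$ on $\pi$ and by $-1$ on $\psi'$. A member $\Pi$ of the packet is automorphic if and only if
$$(-1)^{[F:\mathbf Q]}\prod_{v\nmid\infty}\langle z,\Pi_v\rangle=\begin{cases}w(V)&\text{if }\psi'=[2],\\ 1&\text{if }\psi'\text{ is cuspidal.}\end{cases}$$

Here $[2]$ is the parameter of the trivial representation of $PGL_2$. The archimedean sign is computed in [CLa, Ch. 8]. We only use that it is the same in both cases.

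The Steinberg place puts a regular unipotent element in the image of $V$. So the identity component of its projective Zariski closure is either $PSp_{2n}$ or the principal $PGL_2$. The weights exclude the latter. Put $\mathfrak g=\mathfrak{sp}(V)$. By [NT, Theorem 5.3],
$$H^1_f(F,\mathfrak g)=0.\tag{4}$$
Purity gives $H^1_g=H^1_f$ at all finite places for $\mathfrak g$, $V$ and $V(-1)$, where $H^1_g=H^1$ away from $p$.

### 4.2 An auxiliary prime.

Let $\Pi$ be automorphic on $G_m$, with Galois representation $V$ or $V\oplus1\oplus\mathrm{cyc}$. Fix a neat level at a finite set $S$ containing the ramified places and those above $p$. Fix a Hecke operator $h$ at $S$ which acts as the identity on the fixed vectors of $\Pi$.

Choose $\gamma\in G_{F(\zeta_{p^\infty})}$, acting on $V$ with distinct eigenvalues, none equal to 1. Choose places $q_N$, split in $F(\zeta_{p^N})$, whose Frobenius elements tend to $\gamma$ on $V$. Let $\Delta_N=\langle\delta\rangle$ be the $p$-part of the multiplicative group of the residue field. At $q_N$ take as level the kernel of the map from the Iwahori subgroup to $\Delta_N$ given by the first coordinate of the torus. The forms of this level and of the weight of $\Pi$ make a free $O[\Delta_N]$-module $\mathcal M_N$.

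Consider systems of eigenvalues of the spherical operators and of the torus at $q_N$. Fix one, $x_N$, occurring in $\Pi$. Let $Y_N$ be the set of those congruent to $x_N$ which occur in representations not killed by $h$. Let $\mathbf T_N$ be the reduced Hecke algebra with this set of points.

Each $y\in Y_N$ has a Galois representation $\rho_y$. At $q_N$ its semisimplification is $\bigoplus_i(\chi_i\oplus\chi_i^{-1}\mathrm{cyc})$, with characters $\chi_i$ valued in $\mathbf T_N$. Only $\chi_1$ is ramified, and it sends a generator $\tau$ of tame inertia to $\delta$.

Let $\mathbf T$ be the localisation of the ultraproduct of the $\mathbf T_N$ at the prime $\mathfrak p=\{f:f_N(x_N)\to0\}$. Its residue field is $E$. Let $\widehat{\mathbf T}$ be its completion. Let $I$ be the ideal generated by the sequences in $O$ which tend to zero. The rings $\mathbf T_N$ have boundedly many generators, so the maximal ideal of $\mathbf T/I$ is finitely generated.

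Nakayama's lemma takes the following form. If $\mathbf T_N$-modules with boundedly many generators have ultraproduct with zero fibre at $\mathfrak p$, then they are killed by some $f\notin\mathfrak p$.

**Lemma 14.** *The element $\delta-1$ is not nilpotent in $\mathbf T/I$. In particular $\widehat{\mathbf T}$ is not Artinian.*

*Proof.* Otherwise $f_N(\delta-1)^a\in p^{j_N}\mathbf T_N$ for some $a$ and some $f\notin\mathfrak p$, with $j_N\to\infty$. Scale $h$ to be integral, and localise $\mathcal M_N$ at $x_N$. The nilpotence of the torus action is bounded by the order $b$ of the Weyl group. So $u=hf_N^b$ satisfies $(\delta-1)^{ab}u\mathcal M_N\subset p^{j_N}\mathcal M_N$.

The first $ab$ non-constant coefficients of $(1+t)^{|\Delta_N|}-1$ are divisible by $p^{N-ab}$. Freeness therefore gives
$$u\mathcal M_N\subset(\delta-1)\mathcal M_N+p^{j'_N}\mathcal M_N,\qquad j'_N=\min(j_N,N-ab).$$
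The invariants of $\Delta_N$ are norms, so $u$ kills them modulo $p^{j'_N}$. Applying this to a primitive eigenvector in $\Pi$ gives $f_N(x_N)\to0$, a contradiction. The last assertion follows by Nakayama's lemma. $\square$

We shall consider families $(\mathcal E_y)$ of de Rham representations of bounded dimension, built from twists of constituents of the $\rho_y$ and trivial characters, with characteristic polynomials in $\mathbf T_N$. Let $A_N$ be the $\mathbf T_N$-algebra they generate. The Galois images have boundedly many topological generators. So by Cayley–Hamilton and Shirshov's theorem, the $A_N$ have boundedly many generators as modules. Let $A$ be their ultraproduct.

**Lemma 15.** *A finite-dimensional module over $A\otimes\widehat{\mathbf T}$ is de Rham above $p$. If $\tau$ acts trivially, it is a continuous representation of $G_{F,S}$.*

*Proof.* Each finite quotient of a stable lattice is a module over $A_N$ for almost all $N$. So it is a subquotient of lattices in representations of bounded weights which become semistable over a fixed field. Liu's theorem [Li] gives the first claim. The second holds because $G_{F,S}$ has finitely many quotients of any given order. $\square$

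On such a module $\tau$ commutes with the limit $\gamma$ of the Frobenius elements. So extensions between $V$ and $1$ or $\mathrm{cyc}$ are unramified at the auxiliary prime. On a deformation of $V$, the element $\tau$ is diagonal in an eigenbasis of $\gamma$.

### 4.3 Removing the Selmer groups.

**Proposition 16.** *Suppose that $V$ is admissible and that $\dim H^1_f(F,V)$ is even. Then there is an admissible $V'$ over $F$ with the same classes in $\mathcal W$ and $\mathcal W_p$, and with*
$$H^1_f(F,V')=H^1_f(F,V'(-1))=0.$$

*Proof.* We use $G_n$, and take $h$ to be the idempotent of the Bernstein components of $\Pi$ above $p$.

*Choice of $\gamma$.* Let $W$ be $V$ or $V(-1)$. Put $B=H^1_f(F,W)$ and $B'=H^1_f(F,W^*(1))$. As 0 and 1 are not weights, the global Euler characteristic formula gives $\dim B=\dim B'$.

A class $b\in B$ gives an extension $0\to W\to\mathfrak g_b\to\mathfrak g\to0$, which governs the deformations of the pair $(V,b)$. Its dual is
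$$0\to\mathfrak g(1)\to\mathfrak g_b^*(1)\to W^*(1)\to0.$$
By purity, $b'\in B'$ is locally trivial away from $p$, and lies in $H^1_e$ above $p$. So it has local lifts with the same properties. By (4) and Poitou–Tate duality it has a global lift $\xi_{b,b'}$ with these properties. Using the universal extension, we choose the lifts bilinearly.

Concretely, $\xi_{b,b'}$ is given by a cochain $\xi_0$ with values in $\mathfrak g(1)=\mathrm{Sym}^2V$ and coboundary $\pm b\cup b'$. Normalise the cocycles $b,b'$ to vanish at $\gamma$. For each pair of eigenvalues $\alpha^{\pm1}$ of $\gamma$, let $H_\alpha\in\mathfrak g$ act by $\pm1$ on their eigenlines and by zero on the others. Put
$$P_\alpha(b,b')=\langle H_\alpha,\xi_0(\gamma)\rangle.$$

For $g,g'$ fixing $V$ and $\zeta_{p^\infty}$, multiplying $\gamma$ by their commutator adds
$$\pm\langle H_\alpha,\ b(g)b'(g')-b(g')b'(g)\rangle$$
to $P_\alpha$. The image of Galois contains a homothety of infinite order, so has no cohomology in $V$, $V(-1)$ or $V(1)$. Hence the values on such $g$ of bases of the three Selmer groups span the full direct sum of the coefficient spaces.

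The possible changes of $P_\alpha$ therefore form an additive group, which spans all pairs consisting of an alternating form for $W=V$ and an arbitrary pairing for $W=V(-1)$. Such a group is Zariski dense in its span. Since $\dim H^1_f(F,V)$ is even, we can make all the $P_\alpha$ non-degenerate. We choose the $q_N$ so that their Frobenius elements tend to this $\gamma$ on all the cochains used.

*The local ring.* A tangent vector of $\widehat{\mathbf T}$ gives a self-dual de Rham deformation of $V$. If the vector kills $\delta$, the deformation is unramified at the auxiliary prime, and hence trivial by (4). By Lemma 14, $\widehat{\mathbf T}=E[[t]]$ with $t=\delta-1$. Modulo $t^2$, the element $\tau$ acts as $1+tH_\alpha$ for one of the $\alpha$.

*Selmer classes do not persist.* For $y\in Y_N$, let $W_y$ be $\rho_y$ or $\rho_y(-1)$, according to $W$. Choose an extension $\mathcal E_y$ of $1$ by $W_y$ with class in $H^1_f$, non-split whenever possible. Since $\overline V$ has no one-dimensional constituent, the trivial residual character lifts to an idempotent $e_0\in A_N$. There is an exact sequence of $A_N$-modules
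$$0\to J_N\to A_Ne_0\to\mathbf T_N\to0.$$
The support of $J_N$ is the set of $y$ with $H^1_f(F,W_y)\ne0$.

Suppose that the zeroth Fitting ideal of the ultraproduct $J$ vanishes in $E[[t]]$. Then $J\otimes E[[t]]$ has positive rank. It is a module over the matrix algebra of the deformation $W_t$ of $W$, so it has $W_t$ as a quotient. We obtain an extension of $1$ by $W_t$ which is generated by $e_0$, and hence non-split modulo $t$. By Lemma 15, its class modulo $t$ is a non-zero $b\in B$.

Modulo $t^2$ it gives a class $\phi\in H^1(\mathfrak g_b)$ which is de Rham above $p$, with $\phi(\tau)=H_\alpha$. Apply global reciprocity to $\phi$ and $\xi_{b,b'}$ modulo $p^j$ at level $q_N$, and pass to the limit. The terms at $S$ vanish, since $H^1_g$ and $H^1_e$ are orthogonal. The term at the auxiliary prime is $P_\alpha(b,b')$, up to a unit. So $P_\alpha(b,\cdot)=0$, a contradiction.

Thus both Fitting ideals are non-zero in $E[[t]]$. Let $u$ be a generator of an open pro-$p$ subgroup of tame inertia at $\ell$ which is unipotent on all $\rho_y$. For some $g$, the function $\mathrm{tr}(g(u-1)^{2n-1})$ is a unit in $\mathbf T$. Its product with suitable elements of the two Fitting ideals is non-zero, so is non-zero at some $y$.

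For this $y$, both Selmer groups vanish and $u$ is regular unipotent. So $\rho_y$ is irreducible, its parameter is cuspidal, and it is Steinberg at $\ell$. By (G1), its semisimplified parameters above $p$ differ from those of $V$ only in hyperbolic summands. Take $V'=\rho_y$. $\square$

### 4.4 The multiplicity formula.

Let $\phi_v$ be the parameter of $\pi_v$. We consider representations of $G_{n+1}(F_v)$ with fixed vectors under a given compact open subgroup, chosen small enough for the representations $\Pi_v$ below.

**Lemma 17.** *Let $\epsilon=+1$, or let $v=\ell$ and $\epsilon=-1$. There are a member $\Pi_v$ of the packet of $\phi_v\oplus[2]$ with $\langle z,\Pi_v\rangle=\epsilon$, and a Hecke operator $h_v$, with the following properties. It is the identity on the fixed vectors of $\Pi_v$. It kills every member $\Pi'$ of a tempered packet $\phi_v\oplus\phi'$ with $\langle z,\Pi'\rangle=-\epsilon$.*

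*Proof.* If $\phi'$ is not discrete then $\langle z,\Pi'\rangle=1$. Only finitely many discrete $\phi'$ occur at the given level.

For $\epsilon=+1$, take a member of the associated L-packet [A, Proposition 7.4.1]. It is not tempered, so the density theorem separates it from the finitely many $\Pi'$ to be killed.

Now let $\epsilon=-1$, and let $\sigma$ be the representation of $G_n(F_\ell)$ with parameter $\phi_\ell$. Write $\mathsf A^\pm$ and $\mathsf S^\pm$ for the sums of the members with $\langle z,\cdot\rangle=\pm1$ in the packets of $\phi_\ell\oplus[2]$ and $\phi_\ell\oplus\mathrm{St}$. On $PGL_2$, the representation induced from $|\cdot|^{1/2}$ is the sum of the trivial and Steinberg representations. So the stable and endoscopic character identities of [A] read
$$|\cdot|^{1/2}\rtimes\sigma=\mathsf A^+-\mathsf A^-+\mathsf S^++\mathsf S^-=\mathsf A^++\mathsf A^-+\mathsf S^+-\mathsf S^-.$$
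Hence $\mathsf A^-=\mathsf S^-$, which is a single representation $\Pi_\ell$, and $|\cdot|^{1/2}\rtimes\sigma=\mathsf A^++\mathsf S^+$. Arthur packets are multiplicity free [M1], so $\Pi_\ell$ is not a constituent of this induced representation. By (G1) it is a constituent of no $\mu\rtimes\sigma$.

At our level the $\mu\rtimes\sigma$ form finitely many algebraic families, each finite over the Bernstein centre. A simple module killed by the annihilator of such a family is a constituent of one of its fibres. So these annihilators act non-trivially on $\Pi_\ell$. So do the annihilators of the finitely many remaining $\Pi'$. The product of all these ideals contains the required $h_\ell$. $\square$

**Proposition 18.** *If $V$ is admissible and $H^1_f(F,V)=H^1_f(F,V(-1))=0$, then $w(V)=1$.*

*Proof.* Suppose that $w(V)=-1$. Apply Lemma 17 with $\epsilon=+1$ at the places of $S\setminus\{\ell\}$, and with $\epsilon=-(-1)^{[F:\mathbf Q]}$ at $\ell$. By (G2) we obtain an automorphic $\Pi$ on $G_{n+1}$ with parameter $\pi\boxplus[2]$. Apply 4.2 with $h=\prod h_v$. Choose $x_N$ so that $\chi_1$ specialises to $1$ or $\mathrm{cyc}$. This is possible because $\Pi_{q_N}$ embeds in a representation induced from $|\cdot|^{-1/2}$.

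*The representation $V$ splits off.* Take $\mathcal E_y=\rho_y$. Let $e\in A_N$ be an idempotent lifting the projector onto the constituents of $\overline V$. The fibre of $A$ at $\mathfrak p$ has the simple modules $V$, $1$ and $\mathrm{cyc}$. By Lemma 15 and the hypothesis, there are no extensions in either direction between $V$ and the other two. So $eA(1-e)$ and $(1-e)Ae$ have zero fibre, and are killed by some $f\notin\mathfrak p$. Wherever $f(y)\neq0$, we have $\rho_y=V_y\oplus D_y$ with $\dim D_y=2$.

Multiply $f$ by the values of the characteristic polynomial of Frobenius on $V_y$ at $\chi_1(\mathrm{Frob})$ and $\chi_1^{-1}\mathrm{cyc}(\mathrm{Frob})$. These are units in $\mathbf T$. The semisimplification of $V_y$ at $q_N$ is now unramified wherever $f(y)\ne0$.

Consider the ring generated by the characteristic polynomials of these $V_y$. If its augmentation ideal had non-zero fibre, we would obtain a non-trivial self-dual de Rham deformation of $V$, unramified outside $S$. This contradicts (4). So, after changing $f$ again, $V_y\cong V$ wherever $f(y)\neq0$.

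By Lemma 14 there is a $y$ with $f(y)\ne0$ and $\delta(y)\neq1$. It occurs in an automorphic $\Pi'$ not killed by $h$.

*The parameter of $\Pi'$ contains $\pi$.* Since $V$ is irreducible, the only alternative is a cuspidal parameter $\pi'$ on $GL_{2n+2}$ with Galois representation $V\oplus D_y$. In that case the Hecke polynomials of $\pi$ divide those of $\pi'$.

By [PT, Theorem D], the $l$-adic representation of $\pi'$ is irreducible for some prime $l$ not below $\ell$. As in 4.1, the $l$-adic monodromy of $\pi$ contains $Sp_{2n}$. So the joint monodromy group has a normal subgroup $Sp_{2n}$, acting in the standard way for $\pi$.

By divisibility, its weights for $\pi'$ are the standard ones and two more. These two form a Weyl-invariant multiset, so are zero. The invariants of $Sp_{2n}$ then form a Galois-stable plane, which is a contradiction.

So the parameter is $\pi\boxplus\psi'$, where $\psi'$ has weights $0,1$. As $\delta(y)$ is non-trivial of odd order, $\psi'$ is not a quadratic twist of $[2]$. Thus it is cuspidal, and it is a principal series at $q_N$.

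The choice of $h$ now gives $\langle z,\Pi'_v\rangle=\langle z,\Pi_v\rangle$ at every finite place. By (G2), the same product equals both $w(V)=-1$ and $1$. This is the desired contradiction. $\square$

*Proof of Theorem 13.* Suppose that the dimension is even, so that $s(V)=-1$. Take $V'$ as in Proposition 16. Theorem 7, applied to $V\oplus V'$, gives $s(V')=-1$. Hence $w(V')=-1$, contrary to Proposition 18. $\square$

### 4.5 Proof of Theorem 1.

We first realise each basis element $W$ of $\mathcal W_p$. Let $\dim W=2n_0$. Then $W$ is the parameter of a supercuspidal representation $\sigma$ of $SO_{2n_0+1}(\mathbf Q_p)$. Choose $n\ge n_0$ with $n\equiv3\bmod4$. Choose characters $\mu_1,\dots,\mu_{n-n_0}$ of $\mathbf Q_p^\times$ such that the $\mu_i^{\pm1}$ are all distinct on $\mathbf Z_p^\times$.

By Shin's Plancherel density theorem [Sh], for any sequence of weights moving away from the walls there is eventually an automorphic representation of $G_n$ over $\mathbf Q$ with the following local components.

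* At $p$ it lies in the Bernstein component of $\mu_1\times\dots\times\mu_{n-n_0}\rtimes\sigma$.
* At one further prime it is the Steinberg representation.
* At another it is a fixed supercuspidal whose parameter is irreducible modulo $p$. For instance, induce a tame character of prime order different from $p$ from the unramified extension of degree $2n$.
* Elsewhere it is unramified.

All its finite $\varepsilon$-constants are determined by these data. So we can choose the weights to obtain an admissible $V_W$ with $w(V_W)=-1$. Its class in $\mathcal W_p$ is $W$, and $s(V_W)=1$ by Theorem 13.

Now let $V$ be any geometric symplectic representation, induced to $\mathbf Q$. Add representations $V_W$ to make its class in $\mathcal W_p$ zero. Then add inductions of the representations of Theorem 9 to make its class in $\mathcal W$ zero. These are crystalline before induction, so they leave the class in $\mathcal W_p$ unchanged. Every added summand has $s=1$ by Theorem 13, and the total has $s=1$ by Theorem 7. Therefore $s(V)=1$. $\square$
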